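# Chaos embedded in noise: the Lyapunov exponent of the strongly forced Duffing neocortical analog

Claude

*Autonomous unpublished manuscript*

**Abstract**—The forced Duffing oscillator has been used to ask whether chaos in a model of neocortex can survive additive noise. We prove that it does when the forcing amplitude $B$ is large. For any fixed positive damping, and for noise amplitudes $\sigma$ from a constant multiple of $B^{1/8}$ up to $B^{5/24-\delta}$, the top Lyapunov exponent is asymptotic to $(\log B)/12\pi+C\sigma^{2/3}B^{-1/12}$. No large value of $B$ is excluded. The first term comes from the deterministic dynamics and the second from the noise. Neither depends on the linear stiffness.

## 1. INTRODUCTION

Ingber, Srinivasan and Nunez [1] reduced a string-and-springs analog of neocortex to the forced Duffing oscillator studied by Ueda [2], and added white noise to position and velocity. They took damping $\alpha=0.05$, forcing $B=5.5$ and noise $\sigma=1$. Their path-integral calculation gave almost the same transient densities for a chaotic case, $\omega_0=0.1$, and a regular case, $\omega_0=1$. They left open whether noise suppresses the chaos at long times.

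One line of rigorous work concerns chaos created by noise. Exponents of order $\varepsilon^{2/3}$ are known for weakly perturbed Hamiltonian oscillators [3], and Baxendale recently proved this law for the unforced Duffing oscillator with small friction and small additive noise [4]. Positivity is also known for weakly damped Euler-like systems [5], for the Hopf normal form with large shear [6], and, with computer assistance, for several autonomous examples [7].

A second line concerns chaos created by forcing. Without noise, positive exponents are obtained after excluding parameters, as for kicked oscillators [8]. Blumenthal, Xue and Young showed that noise can replace this exclusion, for area-preserving maps [9] and for dissipative ones [10]. In those papers the map is prescribed, its critical points are assumed nondegenerate, and an independent perturbation is added at each iterate. We know of no corresponding result for the forced Duffing equation.

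This study proves that, at any fixed damping,

$$\lambda\sim\frac{\log B}{12\pi}+C_\alpha\,\sigma^{2/3}B^{-1/12}\qquad(B\to\infty) \tag{1}$$

when $\nu_0B^{1/8}\le\sigma\le B^{5/24-\delta}$. This noise is small compared with the response, of size $B^{1/3}$, and with the ringing superposed on it, of size $B^{5/24}$. The values used in [1] have $\sigma\approx0.8B^{1/8}$, but our result is asymptotic and does not certify $B=5.5$.

The picture of adiabatic motion interrupted by kicks goes back to asymptotic studies of the deterministic equation [11,12]. The use of noise to avoid critical regions follows [9,10], and the two-thirds power comes from the mechanism of [3,13]. Here the kick has no known closed form, and we assume nothing about its critical points. We use analyticity and area contraction to show that the stationary law avoids them.

Section 2 analyzes the deterministic oscillator. Section 3 adds noise and states the theorem. Section 4 follows a tangent vector through one half-period. Section 5 calculates the limiting law and the exponent. Section 6 concludes.

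## 2. DUFFING ANALOG AT STRONG FORCING

After a shift of time the model is

$$\ddot x+\alpha\dot x+\omega_0^2x+x^3=B\sin t , \tag{2}$$

with $\alpha>0$ and $\omega_0\ge0$ fixed. Put

$$\mu=B^{1/4},\quad K=B^{1/12}=\mu^{1/3},\quad s=\mu t,\quad x=\mu u,\quad \dot x=\mu^2v .$$

With primes denoting $d/ds$,

$$u'=v,\qquad v'=F-u^3-\frac{\alpha}{\mu}v-\frac{\omega_0^2}{\mu^2}u,\qquad F=\mu\sin(s/\mu). \tag{3}$$

Near a zero of the forcing this tends to the inner equation

$$u''+u^3=s, \tag{4}$$

which we treat as the case $\mu=\infty$. Constants $c,C$ in estimates are independent of $B$ and $\sigma$.

### 2.1. The action

Freeze $F$, and let $X$ be the vector field of the Hamiltonian $v^2/2+u^4/4-Fu$. Let $2\pi A(u,v,F)$ be the area enclosed by the orbit through $(u,v)$, and let $T$ be its period. The potential has one critical point, which is nondegenerate for $F\ne0$. Hence $A$ and $T$ are smooth away from the origin of $\mathbb R^3$.

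Give $(u,v,F)$ the weights $(1,2,3)$, so that $A$ and $T$ have degrees $3$ and $-1$. A continuous homogeneous function of degree $d$ is $O(R^d)$, where $R=(A+|F|)^{1/3}$.

The functions $\partial_FA$ and $v\partial_vA-A$ have zero average on each orbit. For any such function $f$, the function $T^{-1}\int_0^T t\,f\circ e^{tX}dt$ solves $XG=f$. We obtain smooth $G_1,G_2$, of degrees $-1$ and $2$, with

$$XG_1=-\partial_FA,\qquad XG_2=v\partial_vA-A .$$

Let $\tilde A$ equal $A+F'G_1+(\alpha/\mu)G_2$ for $R\ge1$, cut off smoothly and symmetrically near $R=0$. When we differentiate along (3), the first-order oscillating terms cancel. For $R\ge1$ the remainder is $O(R^{-4}+R^{-1}/\mu+R^2/\mu^2)$ by homogeneity. Thus

$$|\tilde A-A|\le C(1+A/K),\qquad \tilde A'=-\frac\alpha\mu A+O\big((1+R)^{-4}+R^2/\mu^2\big). \tag{5}$$

For (4) the right side of the second equation is $O((1+|s|)^{-4/3})$. The solution with data $z=(u,v)$ at $s=0$ therefore has limiting actions

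$$I_\pm(z)=\lim_{s\to\pm\infty}A,\qquad |I_\pm(z)-A(z,0)|\le C. \tag{6}$$

### 2.2. Normal form

For $0<s<\pi\mu$ put $\ell=F^{1/3}$, $\Omega=\sqrt3\,\ell$, $m=e^{\alpha s/\mu}$, and

$$q=(m\Omega)^{1/2}(u-\ell),\qquad p=(m/\Omega)^{1/2}(v-\ell'). \tag{7}$$

Substitution in (3) gives a Hamiltonian system, with

$$\begin{aligned}H={}&\frac\Omega2(q^2+p^2)+\frac{\ell\,q^3}{m^{1/2}\Omega^{3/2}}+\frac{q^4}{4m\Omega^2}+\frac12\Big(\frac\alpha\mu+\frac{\ell'}\ell\Big)qp\\&+\frac{\omega_0^2q^2}{2\mu^2\Omega}+\Big(\frac m\Omega\Big)^{1/2}\Big(\ell''+\frac{\alpha\ell'}\mu+\frac{\omega_0^2\ell}{\mu^2}\Big)q .\end{aligned} \tag{8}$$

The frozen energy above its minimum lies between $v^2/2+\ell^2(u-\ell)^2/2$ and $CRA$. So, for $\ell\ge1$, a bound on $A$ gives a bound on $(q,p)$.

**Lemma 1.** *Fix $N$ and a ball in the $(q,p)$ plane. For $\ell\ge\ell_0$ there is an analytic area-preserving change of variables $w=(q,p)+O(\ell^{-3/2})$ that turns $H$ into $h(I,s)+O(\ell^{-N})$. Here $I=|w|^2/2$, $h$ is a polynomial in $I$, and*

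$$h_I=\Omega+O(\ell^{-2}),\qquad h_{II}=-\frac7{12m\ell^2}+O(\ell^{-3}). \tag{9}$$

*The estimates hold on a complex neighborhood of the ball, uniformly in $\mu$. At a fixed distance from either end of the half-period, the change of variables converges as $\mu\to\infty$.*

*Proof.* Say that a coefficient has order $d$ if its $j$th derivative is $O(\ell^{d-3j})$ for every $j$. Then $\ell$, $m^{\pm1}$ and $1/\mu$ have orders $1$, $0$ and $-3$. The six terms of (8) have orders $1,-\frac12,-2,-3,-7,-\frac{11}2$.

Let $P$ collect the terms of highest order $d\le-\frac12$ that have not yet been averaged. There is a polynomial $G$ of order $d-1$ whose bracket with the first term of (8) cancels the difference between $P$ and its rotational average. The time-one flow of $G$ replaces $P$ by that average. Every other term it creates, including $\partial_sG$, has order at most $d-\frac32$. These terms are polynomials, up to a Taylor remainder of arbitrarily low order. Finitely many steps give the stated form, and each step converges as $\mu\to\infty$.

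If $c_3,c_4$ are the cubic and quartic coefficients in (8), the term of order $-2$ in $h$ is

$$\Big(\frac{3c_4}2-\frac{15c_3^2}{4\Omega}\Big)I^2=-\frac{7I^2}{24m\ell^2}.\qquad∎$$

On the ball, $I=mA+o(1)$ as $\ell\to\infty$. Write $w^\perp=(w_2,-w_1)$.

Consider a solution of bounded action leaving a zero of the forcing, forward or backward in time. Restrict to $\ell_0\le\ell\le K/2$, where $|ds|\asymp\ell^2|d\ell|$. Suppose that $w'=h_Iw^\perp+r$ with $r=O(\ell^{-6})$ in $C^1$. A tangent vector $\xi$, written in the $w$ coordinates, obeys

$$\xi'=h_I\xi^\perp+h_{II}(w\cdot\xi)w^\perp+Dr\,\xi .$$

It follows that

$$\Big|\frac{d(w\cdot\xi)}{d\ell}\Big|\le C\ell^{-4}|\xi|,\qquad \Big|\frac{d|\xi|}{d\ell}\Big|\le C|w\cdot\xi|+C\ell^{-4}|\xi| .$$

Let $\xi^0$ be the tangent vector at the zero, in the coordinates $(u,v)$. Integration bounds $\sup|\xi|/\ell$ by $C_{\ell_0}|\xi^0|+C\ell_0^{-2}\sup|\xi|/\ell$, and the last term is absorbed for large $\ell_0$. The determinant of $\xi^0\mapsto\xi$ is bounded above and below. Hence

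$$\frac{|\xi^0|}{C\ell}\le|\xi|\le C\ell|\xi^0|,\qquad \Delta I=O(\ell_1^{-3}),\qquad \Delta(w\cdot\xi)=O(\ell_1^{-2})|\xi^0|, \tag{10}$$

where $\Delta$ denotes the change beyond any level $\ell_1\ge\ell_0$. For (4) this shows that $I\to I_+$ in $C^1$, locally in $z$.

### 2.3. The kick

Let $\beta=\det(dI_+,dI_-)$. Call $c>0$ *exceptional* if $I_+$ is constant on $\{I_-=c\}$.

**Lemma 2.**

*(a) The functions $I_\pm$ are real analytic and proper. Each has exactly one critical point $z_\pm$, which is its only zero. The sets $\{I_+\le c\}$ and $\{I_-\le c\}$ are discs of equal area, strictly increasing in $c>0$.*

*(b) $z_+\ne z_-$, so that $I_*:=I_+(z_-)>0$.*

*(c) There are at most countably many exceptional values. If $c$ is exceptional, then $I_+=c$ on $\{I_-=c\}$. On every other positive level curve of $I_-$, the function $I_+$ takes each value finitely often, and $\beta$ has finitely many zeros.*

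*Proof.* (a) The symmetry $u(s)\mapsto-u(-s)$ gives $I_-(u,v)=I_+(-u,v)$. Properness follows from (6).

For $\mu=\infty$ the coefficients in Lemma 1 are powers of $s$, so its estimates hold for large complex $s$ with $|\arg s|<1$. Introduce a real variable $\tau$ by $ds/d\tau=1/h_I$. Then

$$\frac{dw}{d\tau}=w^\perp+O(|s|^{-N/3}),\qquad \frac{d(s^{4/3})}{d\tau}=\frac4{3\sqrt3}+O(|s|^{-1}).$$

Rotation preserves both the Hermitian norm on $\mathbb C^2$ and $w_1^2+w_2^2$. Start at a large real $s$ with complex data near a real point. Then $s$ stays in the sector, $w$ stays bounded, and $(w_1^2+w_2^2)/2$ converges uniformly as $\tau\to\infty$. The limit is holomorphic in the data, so $I_+$ is analytic.

If $I_+(z)>0$, the covector $\xi^0\mapsto w\cdot\xi$ at level $\ell_1$ has norm at least $c/\ell_1$ by (10). It differs from $dI_+$ by $O(\ell_1^{-2})$, so $dI_+\ne0$. The minimum of $I_+$ is therefore zero.

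A solution with $I_+=0$ has $|w|=O(\ell^{3-N})$. The distance between two such solutions has logarithmic derivative $O(\ell^{-N})$, which is integrable. Since this distance tends to zero, the two solutions coincide. A proper function on the plane whose only critical point is its minimum has discs as sublevel sets. The symmetry gives the equality of areas.

(b) By the symmetry, it suffices to show that the solution with $I_+=0$ has $u(0)>0$. Put $\zeta=u-\ell$ and $f=-\ell''=\frac29s^{-5/3}$.

In the proof of Lemma 1, the generators of order above $-\frac{13}2$ have no linear part and fix the origin. The generator of order $-\frac{13}2$ removes the term $-f\Omega^{-1/2}q$. Hence this solution has

$$(q,p)=(f\Omega^{-3/2},0)+O(\ell^{-7}),$$

and $\zeta>0$ for large $s$. The function

$$U=\tfrac12\zeta'^2+\tfrac32\ell^2\zeta^2+\ell\zeta^3+\tfrac14\zeta^4-f\zeta$$

tends to zero at infinity. Wherever $\zeta>0$ it satisfies

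$$U'=\ell'(3\ell\zeta^2+\zeta^3)-f'\zeta>0 .$$

At a last positive zero of $\zeta$ we would thus have $U<0$, whereas $U=\zeta'^2/2$ there. So $u>s^{1/3}$ for all $s>0$. Since $u$ is differentiable at $0$, this forces $u(0)>0$.

(c) If $I_+$ is constant on $\{I_-=c\}$, that curve is also a level curve of $I_+$, and equality of areas makes the constant $c$. On any other curve $I_+$ is a nonconstant analytic function, and $\beta$ is a nonvanishing multiple of its tangential derivative.

Uncountably many exceptional values would force $\beta\equiv0$, so that every $c>0$ would be exceptional. But $c=I_-(z_+)$ is positive by (b), and it is not exceptional because $I_+$ vanishes at only one point. ∎

## 3. EMBEDDING THE SYSTEM IN NOISE

As in [1], we add independent white noises to both variables:

$$dx=y\,dt+\sigma\,dW_1,\qquad dy=(B\sin t-\alpha y-\omega_0^2x-x^3)\,dt+\sigma\,dW_2. \tag{11}$$

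The cubic term is absent from Eqs. (5) and (6) of [1] as printed. We retain it, following their Eq. (4).

In the variables of (3) the noise amplitudes are $\nu/\mu$ and $\nu/\mu^2$, where $\nu=\sigma B^{-1/8}$. The points $z_n=(-1)^n(u,v)|_{t=n\pi}$ form a time-homogeneous Markov chain. Let $\lambda=\lim_{t\to\infty} t^{-1}\log\|D\varphi_t\|$, where $\varphi_t$ is the stochastic flow of (11).

**Theorem.** *Fix $\alpha>0$, $\omega_0\ge0$, $\nu_0>0$ and $\delta>0$, and let $\nu_0B^{1/8}\le\sigma\le B^{5/24-\delta}$. For all large $B$, the chain has a unique stationary law, and $\lambda$ exists almost surely and is the same for every initial point. There are a probability law $P_\alpha$ and a constant $C_\alpha>0$, depending only on $\alpha$, with the following properties.*

*(i) As $B\to\infty$, uniformly in $\sigma$,*

$$\lambda=(1+o(1))\Big[\frac{\log B}{12\pi}+C_\alpha\,\sigma^{2/3}B^{-1/12}\Big].$$

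*(ii) If also $\sigma B^{-1/8}\to\infty$, the stationary law converges weakly to $P_\alpha$.*

The law $P_\alpha$ is characterized in Section 5.2. The constant is

$$C_\alpha=\frac{c_\alpha}\pi\int I_+^{1/3}dP_\alpha,\qquad c_\alpha=\gamma_0\Big(\frac{49\sqrt3}{144}\Big)^{1/3}\int_0^\pi\frac{e^{-\alpha t/3}}{(\sin t)^{1/3}}\,dt, \tag{12}$$

where $\gamma_0=\pi/[2^{1/3}3^{1/6}\Gamma(1/3)^2]$.

Decreasing $\delta$ only enlarges the range of $\sigma$. We may therefore take $\delta<1/10$ as small as we like, and we use only $\nu_0\le\nu\le K^{1-\delta}$.

**Lemma 3.** *For large $B$ there is a unique stationary law. There is a constant $C_*$ such that, under this law, for every $j$ and all large $B$,*

$$\mathbb P\Big(\sup_{0\le t\le\pi}A>C_*\rho\Big)\le C_j(K\rho)^{-j},\qquad\rho\ge1. \tag{13}$$

*Proof.* Put $\epsilon=K^{-2\delta}$. Itô's formula adds $O(\nu^2(1+R)/\mu^2)$ to the drift in (5). Since $(\partial_uA)^2\le CRA$, the quadratic variation of $\tilde A$ grows at the rate

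$$O\big(\nu^2\mu^{-2}(1+R)(1+A)\big)=O\big(\epsilon(1+A)^2/\mu\big).$$

For large $B$ the drift of $\tilde A$ is at most

$$-\frac{\alpha}{2\mu}\tilde A+\frac C\mu+C(1+|F|)^{-4/3}.$$

Let $D(s)$ be the periodic solution of the linear equation with this right side. It is bounded uniformly in $\mu$, because $\int_0^{\pi\mu}(1+F)^{-4/3}ds\le C$.

Put $V=(\tilde A-D)_+$. For $j\ge3$, Young's inequality bounds the drift of $V^j$ by

$$-\frac{j\alpha}{4\mu}V^j+\frac{C_j\epsilon^{j/2}}\mu .$$

This gives nonexplosion, a stationary law, and $\mathbb EV^j\le C_j\epsilon^{j/2}$. The law is unique because the transition densities are positive. The supermartingale maximal inequality gives $\mathbb P(\sup V>\rho)\le C_j(K^\delta\rho)^{-j}$. Since $j$ is arbitrary, (13) follows. ∎

Over a half-period, the derivative of the flow and its inverse have logarithmic norm at most $C\mu(K^2+\sup A)$. The subadditive ergodic theorem therefore gives $\lambda$, almost surely and in $L^1$. The transition densities extend the almost sure limit to every initial point.

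By (13), the event $\sup A>C_*$ contributes $o(1)$ to every expected logarithm below. We discard it, and stop $w$ if it leaves a fixed larger ball.

## 4. TRANSPORT THROUGH ONE HALF-PERIOD

Put $L=K^\delta$ and take $N\ge5/\delta$ in Lemma 1. The part of a half-period where $\ell\ge L$ is its *plateau*. The interval between two plateaus is a *passage*.

### 4.1. The passage

Let $z=z_n$ be the state at the zero of the forcing, and $\xi^0$ a tangent vector there. The labels "in" and "out" refer to the two ends of the passage, in the $w$ coordinates of the adjacent plateaus.

**Lemma 4.** *Outside an event of probability $O(K^{-j})$ for every $j$, both $|\xi^{\rm in}|/|\xi^0|$ and $|\xi^{\rm out}|/|\xi^0|$ lie between $1/(CL)$ and $CL$, and*

$$I^{\rm in}=e^{\alpha\pi}I_-(z)+o(1),\qquad (w\cdot\xi)^{\rm in}=e^{\alpha\pi}dI_-(z)\xi^0+o(|\xi^0|),$$

$$I^{\rm out}=I_+(z)+o(1),\qquad (w\cdot\xi)^{\rm out}=dI_+(z)\xi^0+o(|\xi^0|).$$

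*Proof.* The passage has length $O(L^3)$ in $s$. Outside a negligible event, the Brownian increments measured from the zero are at most $L^2$. Subtract the resulting noise, of size $O(K^{-2}L^2)$, from $(u,v)$.

The difference solves an ordinary differential equation and has the same tangent vectors. In the $w$ coordinates its vector field is perturbed by $O(K^{-2}L^5)=O(\ell^{-6})$ in $C^1$. So (10) applies path by path. Restoring the noise changes $w$ and the coordinate derivative by a relative amount $O(K^{-1})$.

Up to a fixed level $\ell_1$, the flow and the coordinates converge in $C^1$ to those of (4). Here $m\to e^{\alpha\pi}$ on the incoming side and $m\to1$ on the outgoing side. Beyond $\ell_1$, (10) controls both the true and the limiting equations. Let $B\to\infty$ and then $\ell_1\to\infty$. ∎

### 4.2. The plateau

We return to the time $t\in(0,\pi)$, and put

$$b=K\,w\cdot\xi,\qquad k(t)=\tfrac7{12}e^{-\alpha t}(\sin t)^{-2/3},\qquad g(t)^2=\sqrt3\,e^{\alpha t}(\sin t)^{1/3}.$$

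Lemma 1 and Itô's formula give

$$\begin{aligned}dw&=\mu h_Iw^\perp dt+\frac\nu Kg\,e_1\,dW_1+K^{-1}\mathcal E,\\ d\xi&=\big[\mu h_I\xi^\perp-(1+o(1))\,k\,b\,w^\perp\big]dt+K^{-1}|\xi|\,\mathcal E,\\ db&=\nu g\,(e_1\cdot\xi)\,dW_1+|\xi|\,\mathcal E .\end{aligned} \tag{14}$$

Here $e_1=(1,0)$, and $\mathcal E$ stands for any differential with drift $o(1)$ and diffusion coefficient $o(\nu g)$.

The errors have the following sizes. The nonlinear part of the change of variables and the velocity noise contribute $O(\nu g\ell^{-3/2})$ to the diffusion coefficient. The remainder in Lemma 1 contributes $O(K\mu\ell^{-N})$ to the drift, and the Itô corrections contribute $O(\nu^2K^{-2}\ell^{-1/2})$. The rotation terms cancel in $db$.

In particular, $I$ changes by $o(1)$ in probability across the plateau. Define the norm

$$\|\xi\|^2=|\xi|^2+\nu^{-4/3}b^2 .$$

**Lemma 5.** *The following hold uniformly in the initial data. Except for the first assertion of (a), assume that initially $I\ge\eta$, with $\eta>0$ fixed.*

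*(a) Over any subinterval, the increment of $\log\|\xi\|$ is $O(1+\nu^{2/3}\int k\,dt)$ in $L^2$. If $\nu\to\infty$, its expectation over the plateau is $\nu^{2/3}(c_\alpha I^{1/3}+o(1))$.*

*(b) If $\nu\le(\log K)^2$, then $|b|\le K^\delta|\xi|$ at the end of the plateau, with probability $1-o(1)$.*

*(c) Fix $\theta>0$ with $\theta\le\nu$, and condition on the past at time $\pi-\theta/\nu$. At a fixed level $\ell_1$ before the next zero, the argument of $w$ is a known quantity plus an asymptotically Gaussian variable of variance $\asymp\theta^2$, up to an error $O(\ell_1^{-2})+o(1)$.*

*Proof.* Rotation preserves $\|\xi\|$. By (14), the drift and the quadratic variation rate of $\log\|\xi\|$ are $O(\nu^{2/3}k)$. This proves the first assertion.

For $I\ge\eta/2$ write $\xi=a\,w^\perp+(b/K)\,w/|w|^2$. On each interval used below, $b$ is measured in units that are $o(K)$. Up to errors that vanish in those units, (14) becomes

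$$da=-k\,b\,dt,\qquad db=\nu g\,(e_1\cdot w^\perp)\,a\,dW_1. \tag{15}$$

On each such interval $w$ makes a diverging number of turns, at a speed that is nearly constant during a turn. We may therefore replace $(e_1\cdot w)^2$ and $(e_1\cdot w^\perp)^2$ by their mean $I$ in quadratic variations. A continuous martingale whose quadratic variation has a deterministic limit converges in law to the corresponding Gaussian martingale.

(a) Divide $[\eta',\pi-\eta']$ into windows of length $S\nu^{-2/3}$. On a window, rescale time by $\nu^{2/3}$ and $b$ by $\nu^{-2/3}$. Solutions of linear equations converge in law with such driving martingales [15]. So (15) converges to

$$da=-k\,b\,dt,\qquad db=g\sqrt I\,a\,dW,$$

with $k,g,I$ frozen.

We use the following known result [13,14]. The system $da=b\,dt$, $db=a\,dW$ has exponent $\gamma_0$, and the Poisson equation for its angular diffusion has a bounded solution. Its expected logarithmic growth in time $S$ is thus $\gamma_0S+O(1)$, uniformly in the initial direction.

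By scaling and the $L^2$ bound, each window contributes

$$\gamma_0(k^2g^2I)^{1/3}S+O(1)+o(1)$$

in expectation. The two remaining end intervals contribute $O(1+\nu^{2/3}\eta'^{1/3})$. Sum the windows, let $B\to\infty$, then $S\to\infty$, then $\eta'\to0$. Since $c_\alpha=\gamma_0\int_0^\pi(k^2g^2)^{1/3}dt$, this proves (a).

(b) Consider the part of the plateau after time $\pi-\tau$, where $\tau=\theta/\nu$ and $\theta$ is small. Let $\kappa(t)$ be the integral of $k$ from $t$ to the end of the plateau, and put $\kappa_*=\kappa(\pi-\tau)$. Then

$$\kappa_*\asymp\tau^{1/3},\qquad K\kappa_*\to\infty,\qquad \nu^2\kappa_*^2\int g^2dt\asymp\theta^2 .$$

Normalize the values at time $\pi-\tau$ by $a_0^2+\kappa_*^2b_0^2=1$. By (15),

$$a_{\rm end}=a_0-\kappa_*b_0-\int\kappa\,db+o(1).$$

In $db$, replace $a$ by its noise-free value $a_0-(\kappa_*-\kappa)b_0$. The Itô isometry bounds the error by $O(\theta^2)$ in $L^2$. The remaining integral is asymptotically Gaussian, with variance

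$$I\nu^2\int\kappa^2g^2\big[a_0-(\kappa_*-\kappa)b_0\big]^2dt\ge c\,\theta^2 .$$

The lower bound holds because the bracket is an affine function of $\kappa/\kappa_*\in[0,1]$ whose coefficients have norm bounded below. Hence

$$\limsup\mathbb P(|a_{\rm end}|\le\theta^{3/2})\le C\theta^{1/2}.$$

Also $\kappa_*b_{\rm end}$ is bounded in probability, and $\kappa_*^{-1}=O((\log K)^{2/3})$. Letting $\theta\to0$ proves (b).

(c) On the same interval, now for any fixed $\theta$, the angle turned by $w$ is $\int\mu h_I\,dt+o(1)$. Expand about the initial value of $I$, using (9) and (14). The part not known at time $\pi-\tau$ is

$$\pm\,\nu\int\kappa g\,(e_1\cdot w)\,dW_1+o(1).$$

This is asymptotically Gaussian, with variance $I\nu^2\int\kappa^2g^2dt\asymp\theta^2$.

The change in $I$ on this interval is $O(\nu\tau^{2/3}/K)=O(K^{-2/3})$ in probability. In the passage from level $L$ to level $\ell_1$, it alters the angle by only $O(LK^{-2/3})$. By (10), further changes in $I$ and the remainder $r$ contribute $O(\ell_1^{-2})$. ∎

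## 5. CALCULATION OF THE LIMITING LAW AND THE EXPONENT

It suffices to prove the theorem along a subsequence of any parameter sequence with $B\to\infty$. By Lemma 3 we may assume that the stationary pair $(z_0,z_1)$ converges in law, to a compactly supported limit with equal marginals. We may also assume that $\nu$ is bounded or tends to infinity.

Put $\chi=e^{-\alpha\pi}$. Lemma 4 and the near constancy of $I$ on the plateau give, in the limit,

$$I_-(z_1)=\chi\,I_+(z_0). \tag{16}$$

### 5.1. The limit avoids the critical set

By (10), the limiting map from $z_1$ to the value of $w$ at level $\ell_1$ has Lipschitz constant $O(\ell_1)$. For continuous $\psi$, Lemma 5(c) with a fixed $\theta$ therefore gives, in the limit,

$$\mathbb P\big(|z_1-\psi(z_0)|<\rho,\ I_+(z_0)>\eta\big)\le C_\eta(\ell_1\rho+\ell_1^{-2}).$$

Let $\rho\to0$ and then $\ell_1\to\infty$. Thus $\mathbb P(z_1=\psi(z_0),\,I_+(z_0)>0)=0$, and Lusin's theorem extends this to Borel $\psi$. So when $I_+(z_0)>0$, the conditional law of $z_1$ on the curve (16) has no atoms.

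Let $\varpi(c)=\mathbb P(I_+(z_0)=c)=\mathbb P(I_+(z_1)=c)$. By Lemma 2 there are three cases.

- If $I_+(z_0)=0$, then $I_+(z_1)=I_*>0$.
- If $\chi I_+(z_0)$ is exceptional, then $I_+(z_1)=\chi I_+(z_0)$.
- Otherwise the conditional law of $I_+(z_1)$ has no atoms.

It follows first that $\varpi(0)=0$, and then that $\varpi(c)\le\varpi(c/\chi)$ for $c>0$. Iterating, a positive atom would give infinite total mass. Hence $\varpi\equiv0$.

By (16), the level $I_-(z_1)$ is almost surely positive and not exceptional. Lemma 2(c) now gives

$$\mathbb P(I_+=0)=\mathbb P(\beta=0)=0. \tag{17}$$

For finite $B$, therefore, $I_+(z_n)$ and $|\beta(z_n)|$ are bounded away from zero in probability.

### 5.2. The law $P_\alpha$

If $\nu\to\infty$, we can take $\theta$ arbitrarily large in Lemma 5(c). The angle at level $\ell_1$ is then uniform, up to $O(\ell_1^{-2})$. This error becomes $O(\ell_1^{-1})$ in $z_1$.

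The flow multiplies area by a constant, and $I$ converges to $e^{\alpha\pi}I_-$ in $C^1$ as $\ell_1\to\infty$. So, given $z_0$, the limit $z_1$ has the normalized Liouville law on the curve (16), namely arc length divided by $|\nabla I_-|$. When the curve is a point, $z_1=z_-$. This kernel is weakly continuous and depends only on $\alpha$. We show that it has only one stationary law, by considering the induced chain for $c=I_+$.

Let $M(c)$ be the maximum of $I_+$ on $\{I_-\le\chi c\}$. It is attained on the boundary, and $M$ is continuous and nondecreasing. By (6), $I_*\le M(c)\le\chi c+C$. Let $c_*$ be the least fixed point of $M$.

The curve $\{I_-=\chi c\}$ meets the disc $\{I_+\le\max(\chi c,I_*)\}$. Otherwise it would strictly enclose this disc, which contains $z_-$, and this contradicts the equality of areas. From any starting value, a finite sequence of steps in the support of the kernel thus leads to $[0,I_*]$. From there the iterates of $M$ increase to $c_*$. Every neighborhood of $c_*$ is therefore reached with positive probability.

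The value $\chi c_*$ is not exceptional, since $M(c_*)=c_*\ne\chi c_*$. So $(I_-,I_+)$ are local coordinates at some point of its level curve. The transition laws from all $c$ near $c_*$ then dominate a common nonzero measure, and so does every stationary law. Distinct ergodic stationary laws would be mutually singular, so there is only one.

Call the corresponding law in the plane $P_\alpha$. This proves part (ii), and (17) gives $C_\alpha>0$.

### 5.3. The exponent

Start the system in its stationary law, with an independent uniformly distributed tangent direction. For any $2\times2$ matrix, the mean logarithmic growth of such a direction differs from the logarithm of the norm by a bounded amount.

Let $\xi_n$ be the tangent vector at the start of the $n$th plateau. Use the Euclidean norm for it whenever $w$ is outside the ball. The two norms differ by at most a fixed power of $K$, so

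$$\pi\lambda=\lim_{n\to\infty}n^{-1}\,\mathbb E\log\|\xi_n\| .$$

We estimate one cycle, uniformly in $n$.

If $\nu$ is bounded, the plateau contributes $O(1)$ by Lemma 5(a). If $\nu\to\infty$, that lemma, together with (17) and part (ii), gives $(\pi C_\alpha+o(1))\nu^{2/3}$. The event $I<\eta$ is controlled by the $L^2$ bound, and its probability vanishes as $\eta\to0$.

The passage multiplies the norm by $Q=\|\xi^{\rm out}\|/\|\xi^{\rm in}\|$. By Lemma 4,

$$(CKL^2)^{-1}\le Q\le CKL^2. \tag{18}$$

If $\nu>(\log K)^2$, its contribution is $O(\log K)=o(\nu^{2/3})$, and (i) follows.

Suppose instead that $\nu\le(\log K)^2$. By (17) and Lemma 5(b), with probability $1-o(1)$,

$$|(w\cdot\xi)^{\rm in}|\le K^{\delta-1}|\xi^{\rm in}|=o(|\xi^0|),\qquad \|\xi^{\rm in}\|\le CK^{2\delta}|\xi^0| .$$

Lemma 4 then gives $dI_-\xi^0=o(|\xi^0|)$. Cramer's rule gives

$$|\beta|\,|\xi^0|\le C\big(|dI_+\xi^0|+|dI_-\xi^0|\big).$$

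By (17) and Lemma 4 again, $|(w\cdot\xi)^{\rm out}|/|\xi^0|$ is bounded away from zero in probability. Since $\|\xi^{\rm out}\|\ge\nu^{-2/3}K|(w\cdot\xi)^{\rm out}|$, we obtain $Q\ge K^{1-3\delta}$ with probability $1-o(1)$. Together with (18), this gives

$$\mathbb E\log Q=(1+O(\delta)+o(1))\log K,$$

with an absolute constant in the $O(\delta)$.

Add the plateau contribution and let $\delta\to0$. Since $\log K=\frac1{12}\log B$ and $\nu^{2/3}=\sigma^{2/3}B^{-1/12}$, part (i) follows. ∎

## 6. CONCLUSION

At strong forcing, noise in the range considered does not suppress the chaos of the Duffing analog. Twice per period, the deterministic twist and kick stretch tangent vectors by about $B^{1/12}$. Noise of order $B^{1/8}$ keeps the stationary state away from the places where this stretching fails, and leaves its rate unchanged to leading order. Stronger noise increases the exponent, and dominates once $\sigma\gg B^{1/8}(\log B)^{3/2}$.

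The theorem applies to the damping and to both stiffnesses of [1]. The two cases are both chaotic for large $B$, with the same leading exponent. For $\sigma\gg B^{1/8}$ they also have the same limiting distribution, a long-time counterpart of the similarity observed there.

We have not made the threshold in $B$ explicit, and we do not claim that the power $1/8$ is optimal. The sign of the exponent at $B=5.5$, $\sigma=1$ is not decided here.

**REFERENCES**

1. L. Ingber, R. Srinivasan, and P.L. Nunez, Path-integral evolution of chaos embedded in noise: Duffing neocortical analog, *Mathl. Comput. Modelling* **23** (3), 43-53 (1996).

2. Y. Ueda, Steady motions exhibited by Duffing's equation: A picture book of regular and chaotic motions, in *New Approaches to Nonlinear Problems in Dynamics*, (Edited by P.J. Holmes), pp. 311-322, SIAM, Philadelphia, (1980).

3. P.H. Baxendale and L. Goukasian, Lyapunov exponents for small random perturbations of Hamiltonian systems, *Ann. Probab.* **30**, 101-134 (2002).

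4. P.H. Baxendale, Instability of a nonlinear oscillator with small friction and small additive noise, arXiv:2606.11389 (2026).

5. J. Bedrossian, A. Blumenthal, and S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, *Invent. Math.* **227**, 429-516 (2022).

6. D. Chemnitz and M. Engel, Positive Lyapunov exponent in the Hopf normal form with additive noise, *Commun. Math. Phys.* **402**, 1807-1843 (2023).

7. M. Breden, H. Chu, J.S.W. Lamb, and M. Rasmussen, Rigorous enclosure of Lyapunov exponents of stochastic flows, arXiv:2411.07064 (2024).

8. Q. Wang and L.-S. Young, Strange attractors in periodically-kicked limit cycles and Hopf bifurcations, *Commun. Math. Phys.* **240**, 509-529 (2003).

9. A. Blumenthal, J. Xue, and L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, *Ann. Math.* **185**, 285-310 (2017).

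10. A. Blumenthal, J. Xue, and L.-S. Young, Lyapunov exponents and correlation decay for random perturbations of some prototypical 2D maps, *Commun. Math. Phys.* **359**, 347-373 (2018).

11. J.G. Byatt-Smith, Regular and chaotic solutions of Duffing's equation for large forcing, *IMA J. Appl. Math.* **37**, 113-145 (1986).

12. G. Eilenberger and K. Schmidt, Poincaré maps of Duffing-type oscillators and their reduction to circle maps. I. Analytic results, *J. Phys. A* **25**, 6335-6356 (1992).

13. M.A. Pinsky and V. Wihstutz, Lyapunov exponents of nilpotent Itô systems, *Stochastics* **25**, 43-57 (1988).

14. S.T. Ariaratnam and W.C. Xie, Lyapunov exponent and rotation number of a two-dimensional nilpotent stochastic system, *Dynam. Stability Systems* **5**, 1-9 (1990).

15. T.G. Kurtz and P. Protter, Weak limit theorems for stochastic integrals and stochastic differential equations, *Ann. Probab.* **19**, 1035-1070 (1991).
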